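# Higher Brauer groups and the periodic $J$-homomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study invertible presentable stable $(\infty,n)$-categories. For every $m\geq1$ we construct an invertible $(\infty,4m)$-category over the sphere spectrum which remains non-trivial over every field. The $4m$-th higher Brauer group of any field, or of any non-zero connective $\mathbb E_\infty$-ring, surjects onto the odd part of the image of $J$ in the $(4m-1)$-stem. Thus the higher Brauer groups of an algebraically closed field do not all vanish, contrary to an expectation of Pascaleff, Pavia and Sibilla. Our examples are categorified Gaussian integrals. We prove a Stone–von Neumann theorem and a Maslov index formula for them. From these we deduce that, away from $2$, the $J$-homomorphism extends to a map from periodic real $K$-theory to the nonconnective Brauer spectrum. We end with an application to invertible local systems of higher categories.

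**Contents**

Introduction
1. Presentable $n$-categories and conic sheaves
2. Sheaves of higher categories on linear stacks
3. Gaussian categories
4. The periodic $J$-homomorphism
5. Higher Brauer groups and invertible local systems

## Introduction

This paper is about the higher categorical analogues of line bundles. Let $R$ be a commutative ring. Write $\mathrm{Br}_n(R)$ for the group of equivalence classes of invertible $R$-linear presentable stable $(\infty,n)$-categories, in the sense of Stefanich [Ste20]. Then $\mathrm{Br}_0(R)$ is the Picard group of the derived category and $\mathrm{Br}_1(R)$ is the derived Brauer group. For $n=0,1$ one has

$$\mathrm{Br}_n(R)\cong H^n_{\text{ét}}(R;\mathbb Z)\times H^{n+1}_{\text{ét}}(R;\mathbb G_m).\tag{I.1}$$

The case $n=1$ is due to Toën [Toë12] for compactly generated categories (see also [AG14]), and to Stefanich [Ste23] in general. Its essential content is that an invertible category is étale locally trivial.

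It has been natural to expect this picture to persist. Haugseng raised the possibility of étale local triviality for all $n$ in the setting of $\mathbb E_n$-algebras [Hau17, §1.2]. Pascaleff, Pavia and Sibilla expect that $\mathrm{Br}_n(\Bbbk)=0$ for all $n\geq1$ when $\Bbbk$ is algebraically closed [PPS25, end of Section 3]. Their classification of invertible local systems of $n$-categories [PPS25, Theorem E] is conditional on this vanishing.

We show that the vanishing fails for every field and for infinitely many $n$. The source of the failure is already visible for $n=0$, where the shift $R[1]$ is not locally trivial. The shift turns out to be the first member of an infinite family, governed by Bott periodicity.

### I.1. Main results

For $m\geq1$ put

$$N_m=\prod_{p\text{ odd prime},\ (p-1)\mid 2m}p^{1+v_p(m)}.$$

This is the odd part of the denominator of $B_{2m}/4m$, and so of the order of the image of $J$ in $\pi_{4m-1}\mathbb S$. Its first values are $3,15,63,15,33,4095$.

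**Theorem A** (Theorem 5.1.1, Corollary 5.1.2). *For every $m\geq1$ there is an invertible presentable stable $(\infty,4m)$-category $\mathcal L_{4m}$ with the following property. If $R$ is a field, or any non-zero connective $\mathbb E_\infty$-ring, there is a surjective homomorphism*

$$\mathrm{Br}_{4m}(R)\longrightarrow\mathbb Z/N_m$$

*which sends the base change of $\mathcal L_{4m}$ to a generator. In particular $\mathrm{Br}_{4m}(\mathbb C)\neq0$ and $\mathrm{Br}_{4m}(\mathbb S)\neq0$.*

These classes cannot be killed by a cover in any topology on schemes, since they survive over every non-zero commutative ring.

The groups $\mathrm{Br}_n(R)$ are the homotopy groups $\pi_{-n}$ of a spectrum $\mathfrak{br}(R)$, whose connective cover is the Picard spectrum. The classical $J$-homomorphism is the map $ko\to\mathfrak{br}(\mathbb S)$ which sends a vector space $V$ to the sphere $\mathbb S^V$. Theorem A follows from its extension to negative degrees.

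**Theorem B** (Theorem 4.2.3). *There is a map of spectra*

$$J\colon KO[\tfrac12]\longrightarrow\mathfrak{br}(\mathbb S)[\tfrac12]$$

*which agrees with the classical $J$-homomorphism on $KO^0$ of finite complexes, and which sends a generator of $\pi_{-4m}KO[\frac12]$ to the class of $\mathcal L_{4m}$.*

To construct $\mathcal L_{4m}$, we first write spheres as Gaussian integrals. A non-degenerate quadratic form $q$ on a real vector space $W$ has a sheaf-theoretic exponential $e^q$. Its integral over $W$ is the sphere of the positive part of $q$. More generally, a non-degenerate $(-1)^j$-symmetric form on $W$ is a quadratic function of degree $2j$ on the classifying stack $B^jW$. Its exponential is an invertible sheaf of $2j$-categories, and we set

$$\mathcal G_j(W)=\int_{B^jW}e^q,\qquad\mathcal L_{4m}=\mathcal G_{2m}(\mathbb R,x^2).$$

**Theorem C** (Theorems 3.1.3 and 3.2.1). *Let $j\geq1$. The presentable $2j$-category $\mathcal G_j(W)$ is invertible, and each Lagrangian in $W$ trivializes it. The trivializations given by two transverse Lagrangians are canonically equivalent. For three pairwise transverse Lagrangians, the failure of these equivalences to compose is $\mathcal G_{j-1}$ of the Maslov form, taken with a sign depending only on $j$.*

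The last assertion links different categorical levels, and it is this link that produces Bott periodicity.

Finally, we obtain an unconditional form of the classification in [PPS25].

**Theorem D** (Theorem 5.2.1). *Let $\Bbbk$ be a field, let $n\geq1$, and let $X$ be a pointed $n$-connected space. The group of invertible local systems of $\Bbbk$-linear presentable $n$-categories on $X$ is*

$$\mathrm{Br}_n(\Bbbk)\times\mathrm{Hom}(\pi_{n+1}X,\Bbbk^\times),$$

*and the first factor is non-zero whenever $4$ divides $n$.*

We do not determine the order of $\mathcal L_{4m}$, nor the groups $\mathrm{Br}_n$ for $n$ not divisible by $4$. We also do not claim that $\mathcal L_{4m}$ comes from an invertible $\mathbb E_{4m}$-ring spectrum, so Haugseng's question is not decided in its original setting.

### I.2. Earlier work

The exponential sheaves and their Fourier transform are due to Tamarkin [Tam18]. Scholze showed that Tamarkin's coefficients form an $\mathbb R_{>0}$-torsor over the sphere spectrum [Sch25], and this is what lets us work over $\mathbb S$. The relation between quadratic forms, sheaves of spectra and $J$ is central to the work of Jin–Treumann and Jin [JT17, Jin20]. That work concerns deloopings of the connective $J$-homomorphism.

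Producing higher categories by summing over classifying spaces goes back to the finite path integrals of [FHLT10]. In announced work, Johnson-Freyd and Reutter relate invertible semisimple higher categories to the $L$-theory of finite abelian groups. Our construction is a real, stable counterpart of that idea. Section 2 belongs to the circle of ideas of [Gai15, Ste21] and of the higher Cartier duality of Scholze and Stefanich [Sch26]; we prove the statements that we need. Section 3 is modelled on the classical theory of the Weil representation [LV80]. The flat bundles of Section 4 are familiar from the theory of twisted signatures [Mey72].

### Notations and conventions

- "Category" means $(\infty,1)$-category, and "$n$-category" means $(\infty,n)$-category. We follow [HA] for higher algebra.
- The unit of a symmetric monoidal category $\mathcal C$ is $\mathbf 1$, and $\mathrm{Pic}\,\mathcal C$ is its space of invertible objects.
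- Vector spaces are real and finite-dimensional. Groups of linear automorphisms are discrete unless we say otherwise.
- For a closed or open subset $A$ of a manifold, $\mathbb S_A$ is the constant sheaf on $A$ extended by zero.

## 1. Presentable $n$-categories and conic sheaves

This section recalls the definition of higher Brauer groups and sets up the sheaf theory in which Gaussian integrals are taken.

### 1.1. The Brauer spectrum

Let $\mathcal A$ be a stable presentably symmetric monoidal category, and let $\kappa_0$ be the smallest large cardinal. Following [Ste20], put $\mathrm{Pr}_0(\mathcal A)=\mathcal A$, and let $\mathrm{Pr}_{n+1}(\mathcal A)$ be the category of $\kappa_0$-compact $\mathrm{Pr}_n(\mathcal A)$-modules in cocomplete categories. Thus $\mathrm{Pr}_n(\mathcal A)$ is the category $\mathrm{Lin}_{\mathcal A}\mathrm{Pr}^{\mathrm L}_{(\infty,n)}$ of [PPS25]. We use three properties of this construction.

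**(P1)** The category $\mathrm{Pr}_{n+1}(\mathcal A)$ is closed under small colimits and tensor products, and its unit is $\mathrm{Pr}_n(\mathcal A)$. It contains $\mathrm{Mod}_R(\mathrm{Pr}_n(\mathcal A))$ for every commutative algebra $R$ in $\mathrm{Pr}_n(\mathcal A)$. This object is dualizable, and tensoring with it sends $\mathcal C$ to $\mathrm{Mod}_R(\mathcal C)$. See [Ste20, §5.1] and [HA, §4.8.4].

**(P2)** Given $\mathcal A\to\mathcal B$, the category $\mathrm{Pr}_n(\mathcal B)$ is a commutative algebra in $\mathrm{Pr}_{n+1}(\mathcal A)$, and $\mathrm{Pr}_{n+1}(\mathcal B)$ is its category of modules. Moreover $\mathrm{Pr}_n$ takes pushouts to relative tensor products. This follows inductively from (P1), since a module over a $\kappa_0$-compact algebra is $\kappa_0$-compact exactly when its underlying object is.

**(P3)** Suppose that the transition functors of a small diagram in $\mathrm{Pr}_{n+1}(\mathcal A)$ have linear left adjoints. Then its limit exists, is computed on underlying categories, and is the colimit of the diagram of left adjoints [Ste20, Theorem 5.5.14]. In particular, such limits commute with tensor products and with extension of scalars.

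The endomorphisms of the unit of $\mathrm{Pr}_{n+1}(\mathcal A)$ are the objects of $\mathrm{Pr}_n(\mathcal A)$. Hence $\Omega\,\mathrm{Pic}\,\mathrm{Pr}_{n+1}(\mathcal A)\simeq\mathrm{Pic}\,\mathrm{Pr}_n(\mathcal A)$ as $\mathbb E_\infty$-groups.

**Definition 1.1.1.** The *Brauer spectrum* $\mathfrak{br}(\mathcal A)$ is the spectrum whose $n$-th space is $\mathrm{Pic}\,\mathrm{Pr}_n(\mathcal A)$. We set $\mathrm{Br}_n(\mathcal A)=\pi_{-n}\mathfrak{br}(\mathcal A)$. For an $\mathbb E_\infty$-ring $R$ we write $R$ in place of $\mathrm{Mod}_R$, and we abbreviate $\mathfrak{br}(\mathbb S)$ to $\mathfrak{br}$.

### 1.2. Exponentials of quadratic forms

For a manifold $Z$, let $\mathrm{Shv}(Z)$ be the category of sheaves of spectra, with its six operations [Vol21]. The sheaf $\mathbb S_{[0,\infty)}$ on $\mathbb R$ is idempotent for convolution. Let $\mathcal W\subset\mathrm{Shv}(\mathbb R)$ be the image of convolution with it. This is a symmetric monoidal category with unit $\mathbb S_{[0,\infty)}$. Tamarkin's category is

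$$\mathcal T(Z)=\mathrm{Shv}(Z)\otimes\mathcal W\subset\mathrm{Shv}(Z\times\mathbb R_t).$$

A continuous function $f$ on $Z$ gives an invertible object $e^f=\mathbb S_{\{t\geq f\}}$. The assignment $f\mapsto e^f$ is a map of $\mathbb E_\infty$-groups, natural in $Z$ [Sch25, §§3, 5].

**Theorem 1.2.1** (Tamarkin, Scholze; [Sch25, §§4, 6]).

1. *Let $\beta\colon V\otimes V'\to\mathbb R$ be a perfect pairing. The integral transform $\mathcal T(V)\to\mathcal T(V')$ with kernel $e^\beta$ is an equivalence. The kernel of its inverse is a shift of $e^{-\beta}$.*
2. *For the standard pairing on $\mathbb R$, it restricts to an equivalence $\mathcal W\otimes\mathcal W\simeq\mathcal T(\mathbb R_{>0})$.*

In our conventions, (2) holds because the transform takes convolution to tensor product, and takes $\mathbb S_{[0,\infty)}$ to $\mathbb S_{(0,\infty)}$.

Suppose that $\mathbb R_{>0}$ acts on a manifold, with action map $a$ and projection $\mathrm{pr}$. We call a sheaf $F$ *equivariant* if $a^*F$ lies in the image of the fully faithful functor $\mathrm{pr}^*$.

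**Definition 1.2.2.** For a vector space $U$, let $\mathcal D(U)\subset\mathcal T(U)$ be the full subcategory of sheaves that are equivariant for the action $\mu\cdot(u,t)=(\mu u,\mu^2t)$.

These subcategories are closed under colimits and tensor products, and are preserved by $f^*$ and $f_!$ for linear maps $f$. They contain $e^q$ for every quadratic form $q$.

**Lemma 1.2.3.** *The multiplication functor $\mathcal W\otimes\mathcal D(U)\to\mathcal T(U)$ is an equivalence.*

*Proof.* Tensoring Theorem 1.2.1(2) with $\mathrm{Shv}(U)$ gives an equivalence

$$\Theta\colon\mathcal W\otimes\mathcal T(U)\longrightarrow\mathcal T(\mathbb R_{>0}\times U).$$

It is pullback along $(\lambda,s,u,t)\mapsto(s,u,t)$, followed by $!$-pushforward along $(\lambda,s,u,t)\mapsto(\lambda,u,s+\lambda t)$. The action

$$\mu\cdot(\lambda,s,u,t)=(\mu^{-2}\lambda,s,\mu u,\mu^2t)$$

descends along both maps. So $\Theta$ matches the equivariant objects on the two sides.

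The subcategory $\mathcal D(U)$ is the kernel of the colimit-preserving functor $\mathrm{cofib}(a^*\to\mathrm{pr}^*\mathrm{pr}_\sharp a^*)$, where $\mathrm{pr}_\sharp$ is left adjoint to $\mathrm{pr}^*$. The category $\mathcal W$ is a retract of $\mathrm{Shv}(\mathbb R)$, hence dualizable, so tensoring with it preserves kernels. The equivariant objects in the source of $\Theta$ therefore form $\mathcal W\otimes\mathcal D(U)$.

In the target the action is free, with slice $\lambda=1$. Restriction to this slice identifies the equivariant objects with $\mathcal T(U)$. At $\lambda=1$ the functor $\Theta$ is multiplication. ∎

**Proposition 1.2.4.**

1. *There is an equivalence $\mathcal D(0)\simeq\mathrm{Sp}$, given by the stalk at $t=0$.*
2. *For linear maps $U'\to U\leftarrow U''$ we have $\mathcal D(U')\otimes_{\mathcal D(U)}\mathcal D(U'')\simeq\mathcal D(U'\times_UU'')$.*
3. *For a linear map $f\colon U'\to U$, the pairing $f_!(-\otimes-)$ makes $\mathcal D(U')$ a self-dual $\mathcal D(U)$-module. If $f$ is surjective, $f^*$ has the left adjoint $f_\sharp=f_!(-\otimes\mathbb S^{\ker f})$, which satisfies base change and the projection formula.*
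4. *The transform of Theorem 1.2.1(1) restricts to an equivalence $\mathcal D(V)\simeq\mathcal D(V')$.*

*Proof.* (1) Equivariant sheaves on $\mathbb R$ are generated by the constant sheaves on $(-\infty,0]$, $\{0\}$ and $[0,\infty)$. Convolution with $\mathbb S_{[0,\infty)}$ kills the first and sends the other two to the unit. So the fully faithful functor $E\mapsto E\otimes\mathbb S_{[0,\infty)}$ has image $\mathcal D(0)$.

(2) The category $\mathrm{Sp}$ is a retract of $\mathcal W$, so we may check the claim after tensoring with $\mathcal W$. By Lemma 1.2.3 it then follows from the same claim for $\mathrm{Shv}$. That claim holds when $U'\to U$ is a projection, by the Künneth formula, and when it is a closed embedding, by localization. Every linear map is a composite of such maps.

(3) By (2), the object $\Delta_!\mathbf 1$ lies in $\mathcal D(U')\otimes_{\mathcal D(U)}\mathcal D(U')$. It is a coevaluation by base change and the projection formula. The second assertion is Poincaré duality.

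(4) The kernels of the transform and of its inverse are equivariant. ∎

## 2. Sheaves of higher categories on linear stacks

We now extend $\mathcal D$ to classifying stacks and to all categorical levels. The goal is the higher Fourier equivalence, Theorem 2.2.2.

### 2.1. Pushforward functors

A *stack* will mean a presheaf of spaces on the category of vector spaces and linear maps. The final stack $*$ is the zero vector space. A connective perfect complex $C$ over $\mathbb R$ defines the stack $U\mapsto\mathrm{Map}(U,C)$, which we again call $C$. Thus $V[a+1]$ is the classifying stack of $V[a]$. Every map from a vector space to $V[a+1]$ factors through the zero section.

**Definition 2.1.1.** For a stack $X$ put

$$\mathcal D_n(X)=\lim_{U\to X}\mathrm{Pr}_n(\mathcal D(U)).$$

For $\mathcal F\in\mathcal D_{n+1}(X)$ and $Y\to X$, the category of *sections* is $\mathcal F(Y)=\lim_{U\to Y}\mathcal F(U)$.

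In particular $\mathbf 1(Y)=\mathcal D_n(Y)$. If $M$ is a space, viewed as a constant stack, then $\mathcal D_n(M)=\mathrm{Fun}(M,\mathrm{Pr}_n(\mathrm{Sp}))$ is the category of local systems of stable presentable $n$-categories on $M$.

We regard $\mathcal D_{n+1}(X)$ as a $2$-category. A morphism in it has a left adjoint if it has linear left adjoints over all $U\to X$, and these commute with restriction.

Call a map $f\colon X\to S$ *$0$-admissible* if its base change to any vector space is a surjection of vector spaces. For $r\geq1$, call every map *$r$-admissible*.

**Proposition 2.1.2.** *Let $f\colon X\to S$ be $r$-admissible.*

1. *The functor $f^*\colon\mathcal D_r(S)\to\mathcal D_r(X)$ has a left adjoint $f_\sharp$, satisfying base change and the projection formula.*
2. *The functor $f^*\colon\mathcal D_{r+1}(S)\to\mathcal D_{r+1}(X)$ has a right adjoint $f_*$, satisfying base change and the projection formula. It is given by $(f_*\mathcal F)(Y)=\mathcal F(X\times_SY)$.*
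3. *The functors in (1) define a morphism $\mathrm{tr}_f\colon f_*\mathbf 1\to\mathbf 1$ in $\mathcal D_{r+1}(S)$, compatible with base change. The transformation $\mathrm{tr}_f\otimes\mathrm{id}\colon f_*f^*\to\mathrm{id}$ exhibits $f_*$ as left adjoint to $f^*$.*

*Proof.* For (1) and (2) it is enough to treat representable $S$, and base change along maps of representables. The general case follows by passing to limits [HA, Corollary 4.7.4.18].

(1) For $r=0$ this is Proposition 1.2.4(3). Let $r\geq1$, and suppose first that $X$ is representable. By (P2), $f^*$ is extension of scalars to the algebra $R=\mathcal D_{r-1}(X)$ in $\mathcal D_r(S)$. This algebra is dualizable, by Proposition 1.2.4(3) if $r=1$ and by (P1) and (P2) if $r>1$. Hence $f^*$ has the linear left adjoint $R^\vee\otimes_R-$. It commutes with base change by Proposition 1.2.4(2) and (P2).

In general, write $X=\mathrm{colim}\,U_i$ with $U_i$ representable. Then $f_\sharp F=\mathrm{colim}\,(f|_{U_i})_\sharp(F|_{U_i})$ is a left adjoint. The projection formula and base change pass to the colimit, since colimits of stacks are universal.

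(2) If $X$ is representable, which includes the case $r=0$, then $f_*$ is restriction of scalars. Otherwise $\mathcal F(X)=\lim\mathcal F(U_i)$. A transition functor has the form

$$\mathcal F(U)\longrightarrow\mathcal D_r(U')\otimes_{\mathcal D_r(U)}\mathcal F(U),$$

so it has a linear left adjoint by (1). By (P3) the limit lies in $\mathcal D_{r+1}(S)$ and commutes with tensor products and base change. It has the universal property of $f_*\mathcal F$.

(3) By (1), the unit $\mathbf 1\to f_*\mathbf 1$ has a left adjoint $\mathrm{tr}_f$, compatible with base change.

If $r=0$, then $\mathcal D_1(X)$ is the category of modules over $R=f_*\mathbf 1$. The pairing $R\otimes R\to R\to\mathbf 1$ defined by $\mathrm{tr}_f$ is perfect, because it is so over each representable by Proposition 1.2.4(3). Thus induction and coinduction along $\mathbf 1\to R$ agree, which is the claim.

If $r\geq1$, the diagonal $\Delta\colon X\to X\times_SX$ is also $r$-admissible. By (2), the unit and counit of $f^*\dashv f_*$ have the form

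$$\eta\colon\mathcal E\to f_*\mathbf 1\otimes\mathcal E,\qquad\varepsilon\colon\mathrm{pr}_{2*}\mathrm{pr}_1^*\mathcal F\to\mathrm{pr}_{2*}(\Delta_*\mathbf 1\otimes\mathrm{pr}_1^*\mathcal F)\simeq\mathcal F.$$

So $\mathrm{tr}_f$ and $\mathrm{tr}_\Delta$ give natural transformations $\eta^L\colon f_*f^*\to\mathrm{id}$ and $\varepsilon^L\colon\mathrm{id}\to f^*f_*$, objectwise left adjoint to $\eta$ and $\varepsilon$. Both $f^*$ and $f_*$ are $2$-functors. The triangle composites of $(\varepsilon^L,\eta^L)$ are therefore left adjoint to those of $(\eta,\varepsilon)$, which are identities. So they are equivalences, and $\eta^L$ is the counit of an adjunction. ∎

**Remark 2.1.3.** The two adjunctions between $f^*$ and $f_*$ are linear and commute with base change. They are thus adjunctions between the objects $\mathbf 1$ and $f_*\mathbf 1$ of $\mathcal D_{r+2}(S)$. We may tensor them with any $\alpha\in\mathcal D_{r+2}(S)$ and take sections. It follows that $f^*\colon\alpha(S)\to\alpha(X)$ has a two-sided adjoint $f_*$, and that all units and counits are compatible with base change.

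**Lemma 2.1.4.** *Let $U,V$ be vector spaces, let $s>b\geq0$, and let $f\colon U\times V[b]\to U$ be the projection. Then $f_*$ is conservative on $\mathcal D_s$, and*

$$\mathcal D_s(U\times V[b])\simeq\mathrm{Mod}_{f_*\mathbf 1}(\mathcal D_s(U)).$$

*Proof.* The functor $f_*$ preserves colimits and satisfies the projection formula. So the second claim follows from the first by the Barr–Beck theorem. We argue by induction on $b$; the case $b=0$ is (P2).

Let $b\geq1$, put $K=U\times V[b]$, and let $z\colon U\to K$ be the zero section. The base change of $z$ to a representable $U'\to K$ is equivalent to $U'\times V[b-1]\to U'$. Let $A=z_*\mathbf 1$, a commutative algebra in $\mathcal D_{s-1}(K)$. For $\mathcal F\in\mathcal D_s(K)$, the projection formula and the inductive hypothesis give

$$\mathcal F(U'\times_KU)\simeq\mathcal D_{s-1}(U'\times_KU)\otimes_{\mathcal D_{s-1}(U')}\mathcal F(U')\simeq\mathrm{Mod}_A(\mathcal F(U')).$$

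Taking the limit over $U'$, we get $z^*\mathcal F\simeq\mathrm{Mod}_A(\mathcal F(K))$, naturally in $\mathcal F$. So a morphism inverted by $f_*$ is inverted by $z^*$, and $z^*$ is conservative. ∎

### 2.2. The higher Fourier transform

**Construction 2.2.1.** For a connective perfect complex $C$ put $Q(C)=\mathrm{Sym}^2(C^\vee)$, viewed as a spectrum. A *quadratic function of degree $n$* on $C$ is a point of $\Omega^{\infty-n}Q(C)$. For vector spaces, the exponential is a natural map of spectra $Q(U)\to\mathfrak{br}(\mathcal D(U))$. It extends to all $C$ as the composite

$$Q(C)\longrightarrow\lim_{U\to C}Q(U)\longrightarrow\lim_{U\to C}\mathfrak{br}(\mathcal D(U)).$$

Thus a quadratic function $q$ of degree $n$ has an exponential $e^q\in\mathrm{Pic}\,\mathcal D_n(C)$. This construction is compatible with sums, pullbacks and homotopies. In particular, two nullhomotopies of $q$ differ by a function $q'$ of degree $n-1$, and the corresponding trivializations of $e^q$ differ by $e^{q'}$.

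A pairing $\beta\colon V\otimes V'\to\mathbb R$ is a quadratic function of degree $a+b$ on $V[a]\times V'[b]$, lying in the summand $V[a]^\vee\otimes V'[b]^\vee$. It vanishes canonically on each factor. If $a\geq1$, it therefore has two nullhomotopies on

$$(*\times_{V[a]}*)\times V'[b]=V[a-1]\times V'[b].$$

Their difference is $\pm\beta$, because $C^\vee\otimes C'^\vee$ is exact in each variable. The same holds for the second variable.

**Theorem 2.2.2.** *Let $\beta$ be a perfect pairing, let $a,b\geq0$, and put $r=a+b$. The functor*

$$\Phi_{a,b}\colon\mathcal D_r(V[a])\to\mathcal D_r(V'[b]),\qquad F\mapsto\mathrm{pr}_{2\sharp}(\mathrm{pr}_1^*F\otimes e^\beta)$$

*is an equivalence.*

*Proof.* The case $(0,0)$ is Proposition 1.2.4(4). We show that the case $(a,b)$, for all perfect pairings, implies the cases $(b,a)$ and $(a+1,b)$. Let $p$ and $p'$ be the maps from $V[a]$ and $V'[b]$ to the point.

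The objects $p_\sharp\mathbf 1$ and $p'_\sharp\mathbf 1$ of $\mathcal D_{r+1}(*)$ are dualizable, with duals $p_*\mathbf 1$ and $p'_*\mathbf 1$, by the projection formulas. The kernel $e^\beta$ is an endomorphism of the unit of $\mathcal D_{r+1}(V[a]\times V'[b])$. By adjunction it is a pairing $p_\sharp\mathbf 1\otimes p'_\sharp\mathbf 1\to\mathbf 1$. By Proposition 2.1.2(3), the associated morphism $p_\sharp\mathbf 1\to p'_*\mathbf 1$ is $\Phi_{a,b}$. So $\Phi_{a,b}$ is an equivalence exactly when this pairing is perfect. That condition is symmetric in the two factors.

Now let $z\colon*\to V[a+1]$ be the zero section. The kernel is trivial on $*\times V'[b]$, so $\Phi_{a+1,b}\,z_\sharp\simeq p'^*$. The right adjoints $z^*$ and $p'_*$ preserve colimits and are conservative, the latter by Lemma 2.1.4. By the Barr–Beck theorem it suffices to show that the induced map of monads

$$p_\sharp p^*\simeq z^*z_\sharp\longrightarrow p'_*p'^*$$

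on $\mathcal D_{r+1}(*)$ is an equivalence. This map is linear, so we evaluate it at $\mathbf 1$. There it is the morphism $p_\sharp\mathbf 1\to p'_*\mathbf 1$ whose kernel compares the two trivializations of $e^\beta$ on $(*\times_{V[a+1]}*)\times V'[b]$. This kernel is $e^{\pm\beta}$, so the morphism is an equivalence by the case $(a,b)$. ∎

## 3. Gaussian categories

In this section we define the categories $\mathcal G_j(W)$ and prove Theorem C. For $j=1$ the constructions are sheaf-theoretic versions of the Schrödinger representations and their intertwining operators.

### 3.1. The Stone–von Neumann theorem

A *$j$-form* is a vector space $W$ with a non-degenerate $(-1)^j$-symmetric bilinear form $\langle-,-\rangle$. We write $\overline W$ for the same space with the negated form. The spectrum $Q(W[j])$ is concentrated in degree $-2j$. Hence quadratic functions of degree $2j$ on $W[j]$ form a *discrete* space, namely the set of $(-1)^j$-symmetric forms on $W$. Let $q_W$ be the function corresponding to the given form.

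**Definition 3.1.1.** The *Gaussian* of a $j$-form $W$ is

$$\mathcal G_j(W)=p_\sharp e^{q_W}\in\mathrm{Pr}_{2j}(\mathrm{Sp}),\qquad p\colon W[j]\to*.$$

We put $\mathcal L_{4m}=\mathcal G_{2m}(\mathbb R,x^2)$.

The functor $\mathcal G_j$ is symmetric monoidal on the groupoid of $j$-forms under orthogonal sum. To see this, consider pairs $(X,F)$ with $F\in\mathcal D_{2j}(X)$, where $X$ is taken representable if $j=0$. They form a symmetric monoidal category under external product, and $W\mapsto(W[j],e^{q_W})$ is symmetric monoidal. The functor $(X,F)\mapsto p_\sharp F$ is left adjoint to the inclusion of the pairs with $X=*$, so it is oplax monoidal. Its structure maps are invertible by base change and the projection formula.

If $W$ is a local system of $j$-forms on a space $M$, we write $W[j]\to M$ for the associated family of stacks. The same formula defines $\mathcal G_j(W)\in\mathcal D_{2j}(M)$, compatibly with base change.

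**Example 3.1.2.** Let $j=0$, and split the vector bundle underlying $W$ into positive and negative definite parts $W_+\oplus W_-$. By Proposition 1.2.4, the fibres of $\mathcal G_0(W)$ are $\mathbb S^W\otimes\Gamma_c(\{q_W\leq0\};\mathbb S)$. Scaling the positive coordinates to zero is a fibrewise proper deformation retraction of the cone $\{q_W\leq0\}$ onto $W_-$. Hence

$$\mathcal G_0(W)\simeq\mathbb S^{W_+}$$

as local systems of spectra on $M$.

For the rest of this section let $j\geq1$, and put $n=2j$, $X=W[j]$ and $\alpha=e^{q_W}$. By Proposition 2.1.2(3), $\mathcal G_j(W)\simeq p_*\alpha$. Its category of sections over $M$ is $\alpha(X)$, the category of $\alpha$-twisted sheaves of $(n-1)$-categories on $X$.

Let $\Lambda\subset W$ be a Lagrangian sub-local system, with maps $i\colon\Lambda[j]\to X$ and $\pi\colon\Lambda[j]\to M$. The function $i^*q_W$ has a unique nullhomotopy, which trivializes $i^*\alpha$. The map $i$ has fibre $(W/\Lambda)[j-1]$, so it is $(n-2)$-admissible. By Remark 2.1.3 we get morphisms

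$$t_\Lambda=i_*\pi^*\colon\mathbf 1\to\mathcal G_j(W),\qquad u_\Lambda=\pi_\sharp i^*\colon\mathcal G_j(W)\to\mathbf 1,$$

with $u_\Lambda$ left adjoint to $t_\Lambda$. The morphism $t_\Lambda$ corresponds to the object $\mathcal S_\Lambda=i_*\mathbf 1$ of $\alpha(X)$.

**Theorem 3.1.3.** *The morphism $t_\Lambda$ is an equivalence. For every $j$-form $W$, the Gaussian $\mathcal G_j(W)$ is invertible, with inverse $\mathcal G_j(\overline W)$.*

*Proof.* We may assume that $M$ is a point, and it suffices to show that $u_\Lambda$ is an equivalence. Choose a complementary Lagrangian $\Lambda'$ and put $K=\Lambda'[j]$. Then $X=\Lambda[j]\times K$, and $\alpha=e^\beta$ for a perfect pairing $\beta$.

Let $\mathcal E=\mathrm{pr}_{2*}\alpha\in\mathcal D_n(K)$, and let $z\colon*\to K$ be the zero section. We have $z^*\mathcal E\simeq\pi_*\mathbf 1$, so $\mathrm{tr}_\pi$ is adjoint to a morphism $\psi\colon\mathcal E\to z_*\mathbf 1$. On sections over $K$, the morphism $\psi$ is $u_\Lambda$. On sections over $z$, it is the composite

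$$\mathcal D_{n-1}(\Lambda[j])\longrightarrow\alpha\big(\Lambda[j]\times(*\times_K*)\big)\longrightarrow\mathcal D_{n-1}(*\times_K*)$$

of a pullback and a $\sharp$-pushforward. The two arrows use the trivializations of $\alpha$ coming from the two copies of the point. These differ by $e^{\pm\beta}$ on $\Lambda[j]\times\Lambda'[j-1]$. So $z^*\psi$ is a Fourier transform $\Phi_{j,j-1}$, which is an equivalence by Theorem 2.2.2. As $z^*$ is conservative, $\psi$ is an equivalence, and so is $u_\Lambda$.

For the second claim, apply the first to the diagonal Lagrangian in $W\oplus\overline W$. ∎

### 3.2. The Maslov index formula

Let $\Lambda_1,\Lambda_2,\Lambda_3$ be pairwise transverse Lagrangian sub-local systems of $W$. Then $\Lambda_3$ is the graph of an isomorphism $\varphi\colon\Lambda_1\to\Lambda_2$. The *Maslov form*

$$\mu(y,y')=\langle\varphi y,y'\rangle$$

on $\Lambda_1$ is non-degenerate. It is $(-1)^{j-1}$-symmetric because $\Lambda_3$ is isotropic.

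We write $\mathcal S_a$ for $\mathcal S_{\Lambda_a}$. By Theorem 3.1.3, $\mathrm{Aut}(\mathcal S_a)\simeq\mathrm{Pic}\,\mathcal D_{n-2}(M)$.

**Theorem 3.2.1.** *Each ordered pair of transverse Lagrangians determines an equivalence $T_{ab}\colon\mathcal S_a\to\mathcal S_b$. There is a sign $\epsilon_j$, depending only on $j$, such that*

$$[T_{13}^{-1}T_{23}T_{12}]=[\mathcal G_{j-1}(\Lambda_1,\epsilon_j\mu)]\quad\text{in }\pi_0\mathrm{Pic}\,\mathcal D_{n-2}(M).$$

*Proof.* Put $X_a=\Lambda_a[j]$, with maps $i_a\colon X_a\to X$ and $\pi_a\colon X_a\to M$. Let $z_a\colon M\to X_a$ and $z\colon M\to X$ be the zero sections. Transversality says that $X_a\times_XX_b=M$ for $a\neq b$. Since $Q(0)=0$, the trivializations of $\alpha$ on $X_a$ and $X_b$ agree canonically there. Base change therefore gives

$$i_a^*\mathcal S_b\simeq z_{a*}\mathbf 1\qquad(a\neq b).\tag{3.1}$$

*Step 1: the intertwiners.* Let $\delta_a\colon\mathbf 1\to i_a^*\mathcal S_a$ be the unit of $i_{a*}\dashv i_a^*$. Let $\mathrm{ev}_a\colon i_a^*\mathcal S_a\to\mathbf 1$ be the counit of $i_a^*\dashv i_{a*}$. A morphism $T\colon\mathcal S_a\to\mathcal S_b$ has the *coefficient*

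$$c(T)=z_b^*\mathrm{ev}_b\circ z^*T\circ z_a^*\delta_a.$$

This is an endomorphism of the unit of $\mathcal D_{n-1}(M)$, that is, an object of $\mathcal D_{n-2}(M)$. The assignment $c$ is linear for the action of such objects.

By adjunction and (3.1), giving $T$ is equivalent to giving either of

$$i_a^*T\circ\delta_a\colon\mathbf 1\to z_{a*}\mathbf 1,\qquad\mathrm{ev}_b\circ i_b^*T\colon z_{b*}\mathbf 1\to\mathbf 1.$$

Units and counits commute with base change. So the first morphism is adjoint to $c(T)$ under $z_a^*\dashv z_{a*}$, and the second is adjoint to $c(T)$ under $z_{b*}\dashv z_b^*$. In particular $c$ is an equivalence of spaces. Define $T_{ab}$ by $c(T_{ab})=\mathbf 1$. Then

$$i_a^*T_{ab}\circ\delta_a\ \text{ is the unit }\mathbf 1\to z_{a*}\mathbf 1,\qquad\mathrm{ev}_b\circ i_b^*T_{ab}\simeq\mathrm{tr}_{z_b}.\tag{3.2}$$

Under $u_{\Lambda_b}\dashv t_{\Lambda_b}$, the morphism $T_{ab}$ corresponds to the composite of counits

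$$\pi_{b\sharp}z_{b\sharp}\mathbf 1\to\pi_{b\sharp}\mathbf 1\to\mathbf 1.$$

This composite is invertible because $\pi_bz_b=\mathrm{id}$. By Theorem 3.1.3, $T_{ab}$ is invertible too. By linearity, the class we must compute is $c(T_{23}T_{12})$.

*Step 2: the coefficient is an integral.* Let $Y=M\times_XX_2=(W/\Lambda_2)[j-1]$, with projection $h\colon Y\to M$. On $Y$, the sheaf $\alpha$ has one trivialization from $M$ and one from $X_2$. Let $\gamma\in\mathrm{Pic}\,\mathcal D_{n-1}(Y)$ be their ratio, so that $z^*\mathcal S_2\simeq h_*\gamma$.

For $a=1,3$, the factorization $z=i_az_a$ exhibits $\gamma$ as the pullback of the analogous ratio on $X_a\times_XX_2=M$. That ratio is canonically trivial, so we obtain $\phi_a\colon\mathbf 1\simeq\gamma$. The pullback along $z_a$ of the identification $z_{a*}\mathbf 1\simeq i_a^*\mathcal S_2$ is $h_*\phi_a$. By (3.2), $c(T_{23}T_{12})$ is the composite

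$$\mathbf 1\longrightarrow h_*\mathbf 1\xrightarrow{\,h_*(\phi_3^{-1}\phi_1)\,}h_*\mathbf 1\xrightarrow{\ \mathrm{tr}_h\ }\mathbf 1.$$

The three arrows are the functor $h^*$, tensoring with the object $\phi_3^{-1}\phi_1\in\mathrm{Pic}\,\mathcal D_{n-2}(Y)$, and the functor $h_\sharp$. Therefore

$$c(T_{23}T_{12})\simeq h_\sharp(\phi_3^{-1}\phi_1).$$

*Step 3: the integrand is Gaussian.* All the trivializations above are exponentials of nullhomotopies in $Q$. Hence $\phi_3^{-1}\phi_1=e^{q'}$, where $q'$ is a quadratic function of degree $2j-2$ on $(W/\Lambda_2)[j-1]$. Such functions form a local system of sets over $M$, so we may compute $q'$ at a single point.

Represent $Q(C)$ by the quadratic part of the free graded-commutative dg algebra on $C^\vee$. A function is then a cocycle, and a nullhomotopy is a primitive. Choose dual bases of $\Lambda_2$ and $\Lambda_1$, with coordinates $x_r$ and $y_r$ of cohomological degree $j$. Up to a universal non-zero constant, $q_W=\sum x_ry_r$.

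Replace $X_2\to X$ by a fibration, by adjoining variables $\eta_r$ of degree $j-1$ with $d\eta_r=y_r$. On this model $q_W$ has the primitive

$$\kappa=(-1)^j\sum x_r\eta_r.$$

On $X_1$ and $X_3$ the cocycle $q_W$ is strictly zero. So for $a=1,3$, the difference of the two nullhomotopies on $X_a\times_XX_2$ is the restriction of $\kappa$. The trivialization $\phi_a$ comes from a primitive of this restriction, which is unique up to contractible choice.

For $a=1$ we have $x=0$, and we take the primitive $0$. For $a=3$ we have $x_r=\sum_s\mu_{sr}y_s$. Since $\mu$ is $(-1)^{j-1}$-symmetric,

$$\kappa=(-1)^j\sum\mu_{sr}y_s\eta_r=d\Big(\tfrac{(-1)^j}2\sum\mu_{sr}\eta_s\eta_r\Big).$$

Now restrict to $Y$, where $x=y=0$ and the $\eta_r$ are coordinates. We find that $q'$ is a universal non-zero multiple of $\mu$ on $W/\Lambda_2\cong\Lambda_1$. Positive multiples of a form are naturally isometric to it. Hence $h_\sharp e^{q'}\simeq\mathcal G_{j-1}(\Lambda_1,\epsilon_j\mu)$. ∎

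## 4. The periodic $J$-homomorphism

We now assemble the Gaussians of all levels into a single map of spectra. For a local system $W$ of $j$-forms on a space $M$, put

$$g_j(W)=[\mathcal G_j(W)]-[\mathcal G_j(\overline W)]\in\mathfrak{br}^{2j}(M).$$

Then $g_j(\overline W)=-g_j(W)$. Throughout this section, a sign $\pm$ is independent of $M$ and of the classes on it.

### 4.1. Integration over a surface

Fix a closed oriented hyperbolic surface $B$ of genus $2$, and lift its holonomy to $SL_2(\mathbb R)$. This gives a local system $\xi$ of symplectic planes on $B$. The projectivization of $\xi$ is the unit tangent bundle of $B$, so $\xi$ has Euler number $\pm1$.

A stable framing of $B$ gives a stable homotopy class $[B]\in\pi_2\Sigma^\infty_+B$ lifting the fundamental class. We write $x/[B]$ for the slant product with it, in any cohomology theory.

**Proposition 4.1.1.** *Let $j\geq1$ and let $V$ be a local system of $(j-1)$-forms on a space $M$. Then*

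$$g_j(V\boxtimes\xi)/[B]=\pm4\,g_{j-1}(V)\quad\text{in }\mathfrak{br}^{2j-2}(M).$$

*Proof.* Triangulate $B$ and order the vertices. At each vertex $v$ choose a line $\ell_v\subset\xi_v$, so that the lines at the ends of each edge are distinct after parallel transport. For a triangle $\Delta$, define two signs. Let $o(\Delta)$ compare its vertex order with the orientation of $B$. Let $s(\Delta)$ be the cyclic order of its three lines in $\mathbb{RP}^1$. We claim that

$$\sum_\Delta o(\Delta)s(\Delta)=\pm4.\tag{4.1}$$

Consider the flat bundle of hyperbolic planes over $B$. The integral of the fibrewise area form over a section does not depend on the section. For the tautological section it is the area $4\pi$ of $B$. Choose instead a section which maps the triangles to geodesic triangles, and let its value at each $v$ tend to the boundary point $\ell_v$. An ideal triangle has area $\pi$, and (4.1) follows.

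Now view $\mathcal G_j(V\boxtimes\xi)$ as a map

$$B\longrightarrow P=\mathrm{Map}(M,\mathrm{Pic}\,\mathrm{Pr}_{2j}(\mathrm{Sp})),\qquad\pi_2P=\mathfrak{br}^{2j-2}(M).$$

The Lagrangians $V\otimes\ell_v$ give a nullhomotopy on the vertices. The intertwiners of Theorem 3.2.1 extend it over the edges. So the map factors, up to homotopy, through the quotient of $B$ by its $1$-skeleton. This quotient is a wedge of $2$-spheres indexed by the triangles.

On the sphere of $\Delta$, oriented by the vertex order, the class is $[T_{13}^{-1}T_{23}T_{12}]$, up to a universal sign. The Maslov form of three lines in a symplectic plane has rank one, and its sign is their cyclic order. So the Maslov form of the three Lagrangians $V\otimes\ell_v$ is isometric to $V$ or $\overline V$ according to $s(\Delta)$. Apply Theorem 3.2.1, and subtract the same computation for $\overline V$. This gives

$$g_j(V\boxtimes\xi)/[B]=\pm\sum_\Delta o(\Delta)s(\Delta)\,g_{j-1}(V),$$

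and (4.1) concludes the proof. ∎

### 4.2. From forms to real $K$-theory

Let $\mathrm{gw}$ be the connective spectrum obtained by group completing the groupoid of non-degenerate real symmetric forms. It is a ring spectrum under tensor product. Let $\iota$ be the involution induced by $W\mapsto\overline W$. Since $\mathcal G_{2m}$ is symmetric monoidal with invertible values, $g_{2m}$ is induced by a map of spectra

$$g_{2m}=\mathcal G_{2m}\circ(1-\iota)\colon\mathrm{gw}\longrightarrow\Sigma^{4m}\mathfrak{br}.$$

Giving the orthogonal groups their usual topology, and passing to maximal compact subgroups, defines the signature map

$$\mathrm{sig}\colon\mathrm{gw}\to ko,\qquad W\mapsto W_+-W_-.$$

It is multiplicative on the cohomology of finite complexes. Put

$$\tilde{\mathsf b}=[\xi\boxtimes\xi]/[B\times B]\in\pi_4\mathrm{gw},\qquad\mathsf b=\mathrm{sig}(\tilde{\mathsf b})\in\pi_4ko.$$

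We use a consequence of Karoubi's fundamental theorem ([Kar80]; see also [Schl17, §7]). After inverting $2$, the cokernel of the hyperbolic map $K_i(\mathbb R)\to\pi_i\mathrm{gw}$ is the $L$-group $L_i(\mathbb R)[\frac12]$. This group is $\mathbb Z[\frac12]$ if $4\mid i$, and zero otherwise.

**Lemma 4.2.1.** *The class $\mathsf b$ is twice a generator of $\pi_4ko$. The signature identifies $ko[\frac12]$ with the summand $\mathrm{gw}^-$ of $\mathrm{gw}[\frac12]$ on which $\iota=-1$.*

*Proof.* Choose a compatible complex structure $I$ on the vector bundle $\xi$, so that $\xi\otimes\mathbb C=\lambda\oplus\bar\lambda$ with $\deg\lambda=\pm1$. The positive and negative parts of $\xi\boxtimes\xi$ are the two eigenbundles of $I\otimes I$. So the complexified signature is $\pm(\lambda-\bar\lambda)\boxtimes(\lambda-\bar\lambda)$. Its Chern character has integral $\pm4$, whereas a generator of $\pi_4ko$ has Chern character $\pm2$. This proves the first claim, and shows that $\pi_*ko[\frac12]=\mathbb Z[\frac12][\mathsf b]$.

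Since $\mathrm{sig}\circ\iota=-\mathrm{sig}$, the signature factors through $\mathrm{gw}^-$. It is surjective on homotopy groups, as it sends $\tilde{\mathsf b}^i$ to $\mathsf b^i$. The image of the hyperbolic map is fixed by $\iota$, so $\pi_i\mathrm{gw}^-$ is a quotient of $L_i(\mathbb R)[\frac12]$. The surjection is therefore an isomorphism. ∎

As $g_{2m}\circ\iota=-g_{2m}$, we obtain maps of spectra

$$\bar g_m\colon ko[\tfrac12]\longrightarrow\Sigma^{4m}\mathfrak{br}[\tfrac12],\qquad\bar g_m\circ\mathrm{sig}=g_{2m}.$$

**Lemma 4.2.2.** *Let $M$ be a finite complex and $y\in ko[\frac12]^0(M)$. Then $\bar g_0(y)$ is the image of $y$ under the classical $J$-homomorphism, and for $m\geq0$*

$$\bar g_{m+1}(\mathsf by)=\pm16\,\bar g_m(y).$$

*Proof.* We may assume that $M$ is connected. By Lemma 4.2.1 we may also assume that $y=\mathrm{sig}(x)$ with $x\in\mathrm{gw}^0(M)$. If $x$ is the class of a local system $V$, the first claim is Example 3.1.2. For the second, apply Proposition 4.1.1 twice:

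$$g_{2m+2}(\tilde{\mathsf b}x)=g_{2m+2}(V\boxtimes\xi\boxtimes\xi)/[B\times B]=\pm16\,g_{2m}(V).$$

Now let $x$ be arbitrary. By the group completion theorem, each component of $\Omega^\infty\mathrm{gw}$ is the colimit of the plus constructions $BO(r,r)^+$ of the discrete groups $O(r,r)$. The map $x$ factors through a finite stage. Pulling back $BO(r,r)\to BO(r,r)^+$ gives an acyclic map $M'\to M$, and on $M'$ the class $x$ is a difference of local systems. Acyclic maps induce isomorphisms in every cohomology theory. The identities for local systems hold on any space, so the general case follows. ∎

**Theorem 4.2.3.** *There is a map of spectra $J\colon KO[\frac12]\to\mathfrak{br}[\frac12]$ which agrees with the classical $J$-homomorphism on $KO^0$ of finite complexes, and such that*

$$J(\mathsf b^{-m})=\pm2^{1-4m}[\mathcal L_{4m}]\qquad(m\geq1).$$

*Proof.* Let $M$ be a finite complex and let $i\leq4m$. The theories $ko$ and $KO$ agree on spaces in cohomological degrees $\leq0$. So we can define

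$$J_m\colon KO[\tfrac12]^i(M)\to\mathfrak{br}[\tfrac12]^i(M),\qquad J_m(y)=\pm16^{-m}\,\bar g_m(\mathsf b^my).$$

These homomorphisms are natural and commute with suspension. Take $J_0=\bar g_0$. By Lemma 4.2.2 the remaining signs can be chosen so that $J_{m+1}=J_m$ in degree $4m$. By suspension, the two then agree in all lower degrees.

The $J_m$ thus form a morphism of cohomology theories on finite complexes. Every such morphism is induced by a map of spectra [Ada71]. Finally, $\bar g_m(1)=2[\mathcal L_{4m}]$ for $m\geq1$, by Theorem 3.1.3. ∎

## 5. Higher Brauer groups and invertible local systems

### 5.1. Non-vanishing

Theorem 4.2.3 says that the suspension $\Sigma\mathbf 1$ and the classes $\mathcal L_{4m}$ come from one Bott-periodic family. With finite coefficients, Bott periodicity is implemented by an operation that acts on every spectrum. This lets us detect $\mathcal L_{4m}$ in the Picard group.

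**Theorem 5.1.1.** *Let $\mathcal A$ be a stable presentably symmetric monoidal category and let $m\geq1$. The order of $\mathcal L_{4m}$ in $\mathrm{Br}_{4m}(\mathcal A)/N_m$ is divisible by the order of $\Sigma\mathbf 1$ in $\mathrm{Br}_0(\mathcal A)/N_m$.*

*Proof.* Let $p^f$, with $f\geq1$, be the exact power of a prime dividing $N_m$. Then $p$ is odd and $2(p-1)p^{f-1}$ divides $4m$. By [Ada66, §12] (see also [CK85]) there is a map

$$v\colon\Sigma^{4m}\mathbb S/p^f\longrightarrow\mathbb S/p^f$$

which is an equivalence in complex $K$-theory, and hence in $KO$. Smashing $v$ with $J$, and extending scalars to $\mathcal A$, gives a commutative square

$$\begin{array}{ccc}\pi_{-4m}(KO/p^f)&\xrightarrow{\ J\ }&\pi_{-4m}(\mathfrak{br}(\mathcal A)/p^f)\\ v\downarrow\cong&&\downarrow v\\ \pi_0(KO/p^f)&\xrightarrow{\ J\ }&\pi_0(\mathfrak{br}(\mathcal A)/p^f).\end{array}$$

The groups on the left are cyclic of order $p^f$, generated by $\mathsf b^{-m}$ and $1$. Since $J(1)=[\Sigma\mathbf 1]$, we obtain

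$$v\cdot[\mathcal L_{4m}]=u\,[\Sigma\mathbf 1]\qquad\text{for some }u\in(\mathbb Z/p^f)^\times.\tag{5.1}$$

For every $n$, the group $\mathrm{Br}_n(\mathcal A)/p^f$ is a subgroup of $\pi_{-n}(\mathfrak{br}(\mathcal A)/p^f)$. So (5.1) proves the $p$-primary part of the claim. ∎

**Corollary 5.1.2.** *Let $R$ be a non-zero connective $\mathbb E_\infty$-ring. There is a surjection $\mathrm{Br}_{4m}(R)\to\mathbb Z/N_m$ sending $\mathcal L_{4m}$ to a generator. In particular, formula (I.1) fails for every algebraically closed field and every positive $n$ divisible by $4$.*

*Proof.* The ring $R$ maps to a field $\Bbbk$, so it is enough to treat $\Bbbk$. The group $\mathrm{Br}_0(\Bbbk)=\mathbb Z$ is generated by the suspension. By Theorem 5.1.1, $\mathcal L_{4m}$ spans a copy of $\mathbb Z/N_m$ in $\mathrm{Br}_{4m}(\Bbbk)/N_m$. This copy is a direct summand, because the ring $\mathbb Z/N_m$ is self-injective. For the last assertion, note that $3$ divides every $N_m$. ∎

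**Example 5.1.3.** Theorem 5.1.1 also applies to some periodic rings. The Picard group of $TMF$ is $\mathbb Z/576$, generated by the suspension [MS16]. As $3$ divides $576$, we get $\mathrm{Br}_{4m}(TMF)\neq0$ for all $m\geq1$.

Over the sphere, our classes account for all the $K(1)$-local stems below degree $-1$ at odd primes. Bounded above spectra are $K(1)$-acyclic, and $K(1)$-localization depends only on the base component of the underlying space [Bou87]. Hence

$$L_{K(1)}\mathfrak{br}\simeq\Sigma L_{K(1)}gl_1\mathbb S\simeq\Sigma L_{K(1)}\mathbb S.$$

**Corollary 5.1.4.** *At every odd prime $p$ and for every $n\geq1$, the localization map $\mathrm{Br}_n(\mathbb S)\to\pi_{-n-1}L_{K(1)}\mathbb S$ is surjective.*

*Proof.* The target vanishes unless $2p-2$ divides $n$, and in that case it is a cyclic $p$-group. On homotopy modulo $p$, the localization inverts the Adams map $v_1$. See [Bou79, §4] for both facts. So it suffices to show that no power of $v_1$ kills $[\mathcal L_n]$ in $\pi_*(\mathfrak{br}/p)$.

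By the argument for (5.1), with $f=1$, it is enough to show this for $[\Sigma\mathbf 1]$. For $i\geq1$, the class $v_1^i[\Sigma\mathbf 1]=J(v_1^i)$ is the reduction of a generator of the $p$-primary image of $J$ in the stem $2i(p-1)-1$. That image is a non-zero direct summand [Ada66], so the reduction is non-zero. ∎

### 5.2. Invertible local systems

Let $X$ be any space. An object of $\mathrm{Fun}(X,\mathrm{Pr}_n(\mathcal A))$ is invertible exactly when its stalks are. So the group of invertible local systems of $\mathcal A$-linear presentable $n$-categories on $X$ is the cohomology group $\mathfrak{br}(\mathcal A)^n(X)$. After inverting $2$, Theorem 4.2.3 attaches such a local system to every class in $KO^n(X)$ when $X$ is a finite complex. For highly connected spaces the group splits as follows.

**Theorem 5.2.1.** *Let $\Bbbk$ be a field, let $n\geq1$, and let $X$ be a pointed space with $\pi_iX=0$ for $i\leq n$. Then*

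$$\pi_0\mathrm{Pic}\,\mathrm{Fun}(X,\mathrm{Pr}_n(\Bbbk))\cong\mathrm{Br}_n(\Bbbk)\times\mathrm{Hom}(\pi_{n+1}X,\Bbbk^\times).$$

*If $n=4m$, the first factor surjects onto $\mathbb Z/N_m$.*

*Proof.* The stalk at the base point splits off $\mathrm{Br}_n(\Bbbk)$. The complement is the group of pointed homotopy classes of maps $X\to\mathrm{Pic}\,\mathrm{Pr}_n(\Bbbk)$. The target is $(n+1)$-truncated, with $\pi_{n+1}=\Bbbk^\times$. By obstruction theory and the Hurewicz theorem, this group is $H^{n+1}(X;\Bbbk^\times)\cong\mathrm{Hom}(\pi_{n+1}X,\Bbbk^\times)$. The last assertion is Corollary 5.1.2. ∎

Thus the characters of $\pi_{n+1}X$ appearing in [PPS25, Theorem E] classify exactly the invertible local systems with trivial stalk. When $4$ divides $n$, there are others over every field.
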